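# Sortable biclosed sets and torsion-free classes over preprojective algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Amiot, Iyama, Reiten and Todorov matched the $c$-sortable elements of the Coxeter group of an acyclic quiver with the tilting modules whose torsion-free class is finite. We remove the finiteness hypothesis for every acyclic quiver, replacing group elements by biclosed sets of roots. The main step is to show that biclosed sets classify the torsion-free classes of the preprojective algebra up to their rigid bricks. This also proves Dyer's lattice conjecture and his conjecture on maximal chains for all finite rank Coxeter groups with labels in $\{2,3,\infty\}$.

## 1. Introduction

Let $k$ be an algebraically closed field and $Q$ an acyclic quiver with vertices $1,\dots,n$. Let $\mathcal A$ be the category of finite length modules over the complete preprojective algebra $\Lambda$. It contains $\operatorname{mod}kQ$ as the modules on which the arrows $a^*$ vanish.

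Number the vertices so that $\operatorname{Ext}^1_{kQ}(S_i,S_j)=0$ for $i\le j$, and put $c=s_1\cdots s_n$ in the Coxeter group $W$. Write $\langle-,-\rangle$ for the Euler form of $kQ$, $(-,-)$ for its symmetrization, $\alpha_i$ for the simple roots, and $\Phi^+$ for the positive real roots.

### Previous results

The main theorem of [AIRT] (Theorems 3.11 and 3.16, Corollary 3.18) is as follows. If $w$ is $c$-sortable, the layers $L^j_{\mathbf w}$ of its sorting word are the indecomposables of a torsion-free class $\operatorname{Sub}T_w\subseteq\operatorname{mod}kQ$. Here $T_w$ is support tilting, that is, tilting over its support. The dimension vectors of the layers form the inversion set $\operatorname{Inv}(w)$. Every *finite* torsion-free class arises from a unique such $w$. For Dynkin quivers the bijection is due to Ingalls and Thomas [IT].

The best later results I know of are these.

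* Mizuno and Thomas [MT] describe the corresponding cofinite torsion classes.
* Reading and Speyer [RS2] obtain all clusters in affine type by combining $c$- and $c^{-1}$-sortable elements.
* In Dynkin type, Mizuno [Mi] identifies the torsion classes of $\Lambda$ with $W$.
* In type $\widetilde A$, Barkley [Ba] shows that the poset of biclosed sets is a lattice quotient of the torsion classes of the preprojective algebra, and that its quotients encode exchange graphs. See also [BD]. In the same type, Abou-Yassin [AY] defines sortable biclosed sets by pattern avoidance and matches them with noncrossing partitions. That definition differs from ours.
* Dyer [Dy2] conjectured that biclosed sets always form a complete lattice, and that its maximal chains come from reflection orders. Beyond finite type, these conjectures are known in affine type [BS] and in rank three [B+].

Every connected wild quiver with $n\ge3$ has regular tilting modules [Ri]. For these, both the torsion class and the torsion-free class are infinite, so neither [AIRT] nor its dual applies.

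### Definitions

A set $B\subseteq\Phi^+$ is *closed* if it contains every root in the nonnegative span of two of its elements. It is *biclosed* if $B$ and $\Phi^+\setminus B$ are closed. Let $\mathrm{Bic}$ be the inclusion poset of biclosed sets.

A *plane* is a two-dimensional subspace $P$ spanned by roots. By [Dy1], the roots in $P$ form the root system of a dihedral reflection group. Its two simple roots $\alpha,\beta$ are the *fundamental* roots of $P$, and $\Phi^+\cap P\subseteq\mathbb N\alpha+\mathbb N\beta$. A set is biclosed exactly when it meets each $\Phi^+\cap P$ in an initial segment of one of the two angular orders.

Let $\Phi_c$ be the set of positive roots occurring in factorizations $c=s_{\beta_1}\cdots s_{\beta_n}$ into $n$ reflections. A *$c$-plane* is a plane spanned by two roots of one such factorization. Its fundamental roots can be labelled so that $\langle\alpha,\beta\rangle=0$ (see §5.1), and we then call $\alpha$ its *first root*.

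**Definition.** A biclosed set $B$ is *$c$-aligned* if, whenever it contains a non-fundamental root of a $c$-plane, it contains the first root of that plane. It is *$c$-sortable* if moreover no proper biclosed subset of $B$ contains $B\cap\Phi_c$. Let $\mathrm{Sort}_c$ be the poset of $c$-sortable sets.

This definition uses only the root system and $c$. The alignment condition is modelled on [RS1].

An *exceptional* module is an indecomposable $kQ$-module without self-extensions. These are the modules $E_\beta$ with $\beta\in\Phi_c$ (§5.1). For $B\in\mathrm{Sort}_c$, let $\operatorname{supp}B$ be the union of the supports of its roots, and put
$$\operatorname{fin}B=\{\beta\in B\cap\Phi_c:\langle\gamma,\beta\rangle\ge0\text{ for all }\gamma\in B\},\qquad T_B=\bigoplus_{\beta\in\operatorname{fin}B}E_\beta .$$

A module $X$ is a *brick* if its endomorphisms are scalars, and *rigid* if $\operatorname{Ext}^1(X,X)=0$. Following [DST], a rigid brick of $\mathcal A$ is called *real*. For $\mathcal C\subseteq\mathcal A$ put
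$$N(\mathcal C)=\{\dim X: X\in\mathcal C\text{ a real brick}\},$$
where $\dim$ denotes the dimension vector. For a torsion-free class $\mathcal F$ of $\operatorname{mod}kQ$, let $\widetilde{\mathcal F}$ be the torsion-free class of $\mathcal A$ consisting of the modules filtered by objects of $\mathcal F$. Set $\operatorname{Inv}(\mathcal F)=N(\widetilde{\mathcal F})$.

### Results

**Theorem 1.** *Let $Q$ be any acyclic quiver.*

(a) *For every torsion-free class $\mathcal F\subseteq\operatorname{mod}kQ$, the set $\operatorname{Inv}(\mathcal F)$ is biclosed and $c$-aligned, and $\operatorname{Inv}(\mathcal F)\cap\Phi_c=\{\beta\in\Phi_c:E_\beta\in\mathcal F\}$. If $\operatorname{char}k=0$, then $\operatorname{Inv}(\mathcal F)$ is the set of real roots that are dimension vectors of indecomposables in $\mathcal F$.*

(b) *$\operatorname{Inv}$ is an order isomorphism from the torsion-free classes generated by exceptional modules onto $\mathrm{Sort}_c$. Thus $\mathrm{Sort}_c$ classifies all torsion-free classes up to having the same exceptional modules.*

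(c) *The map $B\mapsto T_B$ is a bijection from $\{B\in\mathrm{Sort}_c:|\operatorname{fin}B|=|\operatorname{supp}B|\}$ onto the isomorphism classes of all basic support tilting $kQ$-modules. Its inverse is $T\mapsto\operatorname{Inv}(\operatorname{Sub}T)$.*

(d) *The finite members of $\mathrm{Sort}_c$ are the sets $\operatorname{Inv}(w)$ with $w$ $c$-sortable, and $T_{\operatorname{Inv}(w)}\cong T_w$.*

(e) *$\mathrm{Sort}_c$ is a complete lattice. Every biclosed set $B$ has a largest $c$-sortable subset $\pi(B)$, and $\pi:\mathrm{Bic}\to\mathrm{Sort}_c$ preserves arbitrary joins and meets. The component of $\varnothing$ in the Hasse diagram of $\mathrm{Sort}_c$ is the whole exchange graph of support tilting modules.*

By (d), the bijection of [AIRT] is the finite part of Theorem 1. The proof rests on the following theorem, which also extends the layers of [AIRT] beyond reduced words. Write $\operatorname{torf}\mathcal A$ for the complete lattice of torsion-free classes of $\mathcal A$. Perpendicular categories are taken with respect to $\operatorname{Hom}$.

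**Theorem 2.** *Let $Q$ be any acyclic quiver.*

(a) *$N$ maps $\operatorname{torf}\mathcal A$ onto $\mathrm{Bic}$. We have $N(\mathcal F)\subseteq N(\mathcal G)$ if and only if every real brick of $\mathcal F$ lies in $\mathcal G$.*

(b) *$\mathrm{Bic}$ is a complete lattice, in which the join of a family is the smallest closed set containing its union. The map $N$ preserves arbitrary joins and meets.*

(c) *Every maximal chain in $\mathrm{Bic}$ is the set of initial sections of a unique total order on $\Phi^+$.*

(d) *If $N(\mathcal G)=N(\mathcal F)\sqcup\{\beta\}$, then ${}^\perp\mathcal F\cap\mathcal G$ contains exactly one real brick. It has dimension $\beta$ and depends only on $N(\mathcal F)$ and $\beta$. For the inversion sets of consecutive prefixes of a reduced word $\mathbf w$, these bricks are the layers $L^j_{\mathbf w}$.*

Parts (b) and (c) prove Dyer's two conjectures for every finite rank Coxeter group with labels in $\{2,3,\infty\}$, since each such group comes from an acyclic quiver. Other labels are not treated here. The join formula in (b) is different from Dyer's proposed formula in terms of Bruhat paths, studied in [GPX].

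The main idea is to deform real bricks to modules over a deformed preprojective algebra, chosen so that only dimension vectors on one line or in one plane survive.

## 2. Preliminaries

We write $(M,M')$ for $(\dim M,\dim M')$, and similarly for other forms. We use $\hom$ and $\operatorname{ext}^1$ for dimensions.

### 2.1. Rigid modules

Over an algebraically closed field, let $\Pi^\nu$ be the deformed preprojective algebra of [CBH], with relation $\sum_{a\in Q_1}(aa^*-a^*a)=\sum_i\nu_ie_i$. Its modules will be finite-dimensional. Taking traces gives $\nu\cdot\dim M=0$. We also have Crawley-Boevey's formula [CB3, Lemma 1]:
$$(M,M')=\hom(M,M')+\hom(M',M)-\operatorname{ext}^1(M,M').\tag{1}$$
It holds for every $\nu$. Indeed, consider the complex
$$\bigoplus_i\operatorname{Hom}(M_i,M'_i)\to\bigoplus_{a\in\overline Q_1}\operatorname{Hom}(M_{s(a)},M'_{t(a)})\to\bigoplus_i\operatorname{Hom}(M_i,M'_i),\tag{2}$$
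whose second map is the linearized relation. Its cohomology groups are $\operatorname{Hom}(M,M')$, $\operatorname{Ext}^1(M,M')$ and, by the trace pairing, the dual of $\operatorname{Hom}(M',M)$.

By (1), a nonzero rigid module has $(M,M)>0$. Since the form is even, a brick is rigid exactly when $(M,M)>0$, and then $(M,M)=2$. Also, a $kQ$-module is rigid over $kQ$ exactly when it is rigid over $\Lambda$. Exceptional modules are bricks, so they are precisely the real bricks in $\operatorname{mod}kQ$.

Part (a) below is the analogue of Mukai's lemma [Mu].

**Lemma 2.1.**

(a) *If $0\to A\to M\to B\to0$ is an exact sequence of $\Pi^\nu$-modules, $M$ is rigid and $\operatorname{Hom}(A,B)=0$, then $A$ and $B$ are rigid.*

(b) *Let $\mathcal W$ be a full exact abelian subcategory of $\Pi^\nu$-modules. The composition factors in $\mathcal W$ of a rigid module $M\in\mathcal W$ are rigid.*

(c) *A two-dimensional subspace contains the dimension vectors of at most two non-isomorphic rigid simple objects of $\mathcal W$.*

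*Proof.* (a) There is an exact sequence
$$0\to\operatorname{Hom}(B,A)\to\operatorname{End}M\to\operatorname{End}A\oplus\operatorname{End}B\to\operatorname{Ext}^1(B,A).$$
Hence $\hom(M,M)\ge\hom(A,A)+\hom(B,B)+(A,B)$. By (1), this says that $\operatorname{ext}^1(M,M)\ge\operatorname{ext}^1(A,A)+\operatorname{ext}^1(B,B)$.

(b) Let $U$ be a simple subobject of $M$, and let $A$ be the largest subobject all of whose composition factors are $U$. By (a), $A$ and $M/A$ are rigid. Thus $(U,U)>0$, so $U$ is rigid. Apply induction to $M/A$.

(c) Non-isomorphic simple objects pair nonpositively, by (1). Among three nonzero nonnegative vectors in a two-dimensional space, one is a nonnegative combination of the other two. That vector would have nonpositive square. ∎

### 2.2. Reflection functors

We use the mutually inverse equivalences
$$\Sigma_i:{}^\perp S_i\to S_i^\perp,\qquad\Sigma_i^*:S_i^\perp\to{}^\perp S_i$$
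of [BK, §2] and [BKT, §5]. They act as $s_i$ on dimension vectors and do not change modules or morphisms at vertices other than $i$. They preserve short exact sequences with all terms in these subcategories. Moreover $\Sigma_i^*=-\otimes_\Lambda I_i$, where $I_i=\Lambda(1-e_i)\Lambda$.

**Lemma 2.2** (cf. [DST]). *We have $N(\mathcal A)=\Phi^+$, and there are finitely many real bricks of each dimension. If $X$ is a non-real brick, then $W\cdot\dim X\subseteq\mathbb N^n$.*

*Proof.* A brick $X\not\cong S_i$ lies in ${}^\perp S_i$ or in $S_i^\perp$, since otherwise it has an endomorphism with image $S_i$. So it reflects to a brick of dimension $s_i\dim X$. Therefore either $W\cdot\dim X\subseteq\mathbb N^n$, or some sequence of reflections takes $X$ to a simple module. In the second case $\dim X\in\Phi^+$ and $X$ is real. In the first case $X$ is not real, because
$$Wv\subseteq\mathbb N^n\ \Longrightarrow\ (v,v)\le0.\tag{3}$$
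To see (3), take $v$ of minimal height in its orbit, so that $(v,\alpha_i)\le0$ for all $i$. Existence and finiteness follow by reflecting and inducting on height. ∎

### 2.3. Hearts

For $\mathcal F\subseteq\mathcal G$ in $\operatorname{torf}\mathcal A$, the *heart* is $H(\mathcal F,\mathcal G)={}^\perp\mathcal F\cap\mathcal G$. It is closed under extensions, and it is nonzero if $\mathcal F\ne\mathcal G$. We write $\operatorname{Filt}$ for extension closure. Parts (a) and (b) below are standard [DIRRT, §3].

**Lemma 2.3.** *Let $H=H(\mathcal F,\mathcal G)$.*

(a) *Every object of $H$ is filtered by bricks in $H$.*

(b) *For each brick $X\in H$ there are $\mathcal F\subseteq\mathcal F_1\subsetneq\mathcal F_2\subseteq\mathcal G$ with $H(\mathcal F_1,\mathcal F_2)=\operatorname{Filt}X$. In particular, the heart of a cover relation has this form.*

(c) *If $M\in H$ and $(M,M)>0$, then $H$ contains a real brick of length at most that of $M$.*

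*Proof.* (a) Let $M\in H$ be indecomposable and not a brick. Choose an endomorphism $f\ne0$ with $f^2=0$. Let $A/\operatorname{im}f$ be the ${}^\perp\mathcal G$-torsion part of $M/\operatorname{im}f$. Then $A$ and $M/A$ lie in $H$, and $A\ne0$. Also $A\ne M$, because $f$ induces a nonzero map $M/\operatorname{im}f\to M$. Now use induction on length.

(b) Let $\mathcal T$ be the torsion class generated by ${}^\perp\mathcal G$ and $X$. Its objects are filtered by objects of ${}^\perp\mathcal G$ and quotients of $X$. Every nonzero map $f:M\to X$ with $M\in\mathcal T$ is onto with kernel in $\mathcal T$. Indeed, if $f$ kills the first term of such a filtration we use induction, and otherwise that term maps isomorphically to $X$, so $f$ splits.

Put $\mathcal F_1=\mathcal T^\perp$ and $\mathcal F_2=(\mathcal T\cap{}^\perp X)^\perp$. Their heart contains $X$, and each of its nonzero objects maps onto $X$ with kernel in the heart. So the heart is $\operatorname{Filt}X$.

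(c) Combine (a), Lemma 2.2 and (3). ∎

## 3. Deforming real bricks

Let $O$ be a complete discrete valuation ring with residue field $k$, uniformizer $\varepsilon$, and fraction field $K$ of characteristic zero. We take $O=k[[\varepsilon]]$ if $\operatorname{char}k=0$, and the Witt vectors otherwise.

For $\lambda\in\mathbb Z^n$, a *$\lambda$-model* is a representation $L$ of $\overline Q$ on finite free $O$-modules satisfying the relation of $\Pi^{\varepsilon\lambda}$. Its *reduction* $L/\varepsilon L$ is a $\Pi^0$-module over $k$. Its *generic fibre* $L_{\overline K}$ is a $\Pi^{\varepsilon\lambda}$-module, and every subquotient of $L_{\overline K}$ has dimension vector in $\lambda^\perp$.

For representations $L,L'$ of any quiver on finite free $O$-modules,
$$\hom(L_{\overline K},L'_{\overline K})\le\hom(L/\varepsilon L,L'/\varepsilon L'),\tag{4}$$
since the rank of a linear system can only drop under reduction.

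**Lemma 3.1.** *A brick $X\in\mathcal A$ with $\lambda\cdot\dim X=0$ is the reduction of a $\lambda$-model.*

*Proof.* The polynomial map $\sum(aa^*-a^*a)$ takes values in the free $O$-module of tuples of matrices of total trace zero. This module contains $\lambda$. By (2), the derivative at $X$ has image equal to the annihilator of $\operatorname{End}X=k$. This is the whole trace-zero space over $k$, so Hensel's lemma applies. ∎

**Proposition 3.2.** *For $\mathcal F\subseteq\mathcal F'\subseteq\mathcal G$ in $\operatorname{torf}\mathcal A$,*
$$N(H(\mathcal F,\mathcal G))=N(H(\mathcal F,\mathcal F'))\sqcup N(H(\mathcal F',\mathcal G)).$$
*In particular, $N(\mathcal G)=N(\mathcal F)\sqcup N(H(\mathcal F,\mathcal G))$ and $N({}^\perp\mathcal F)=\Phi^+\setminus N(\mathcal F)$.*

*Proof.* The right side is contained in the left. Fix $\beta\in\Phi^+$. Since $\beta$ is primitive, we can choose $\lambda\in\mathbb Z^n$ with
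$$\lambda\cdot\beta=0,\qquad\lambda\cdot\gamma\ne0\ \text{ for all integer vectors }0\le\gamma\le\beta\text{ other than }0,\beta.\tag{5}$$
Every $\Pi^{\varepsilon\lambda}$-module of dimension $\beta$ over $\overline K$ is then simple, and by (1) any two are isomorphic. By Lemma 3.1 and (4), any two real bricks $X,Y$ of dimension $\beta$ have $\operatorname{Hom}(X,Y)\ne0$. This proves disjointness.

For the remaining inclusion we adapt Langton's elementary modifications [La].

*Claim. If a $\lambda$-model $L$ of dimension $\beta$ has reduction in $H(\mathcal F,\mathcal G)$, then some $\lambda$-model of dimension $\beta$ has reduction in $H(\mathcal F,\mathcal F')$ or in $H(\mathcal F',\mathcal G)$.*

Set $L_0=L$. Given $L_j$, put $M_j=L_j/\varepsilon L_j$ and take the torsion sequence
$$0\to A_j\to M_j\to B_j\to0,\qquad A_j\in{}^\perp\mathcal F',\quad B_j\in\mathcal F'.$$
Let $L_{j+1}\subseteq L_j$ be the preimage of $A_j$. Then $L_j/L_{j+1}=B_j$, and the submodule $\varepsilon L_j/\varepsilon L_{j+1}$ gives an exact sequence $0\to B_j\to M_{j+1}\to A_j\to0$. By induction, all of $M_j,A_j,B_j$ lie in $H(\mathcal F,\mathcal G)$. If some $B_j=0$, then $M_j\in H(\mathcal F',\mathcal G)$ and we are done.

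Otherwise the length of $L/L_j$ tends to infinity. Since $L_K$ is absolutely simple, Burnside's theorem shows that the image of $O\overline Q$ in $\operatorname{End}_O(L)$ contains $\varepsilon^r\operatorname{End}_O(L)$ for some $r$. So a subrepresentation of $L$ that is not contained in $\varepsilon L$ contains $\varepsilon^rL$. Hence $L_j\subseteq\varepsilon L$ for large $j$, and
$$M_j\cong\varepsilon^{-1}L_j/L_j\subseteq L/L_j .$$
The right side is filtered by $B_0,\dots,B_{j-1}$, so $M_j$ is filtered by submodules of these. Thus $M_j\in\mathcal F'$, which proves the claim.

Now let $\beta\in N(H(\mathcal F,\mathcal G))$ have height $h$. There are finitely many real bricks of length at most $h$. By repeated use of Lemma 2.3(b), refine $\mathcal F\subseteq\mathcal F'\subseteq\mathcal G$ to a finite chain in which each consecutive heart either contains no such brick, or equals $\operatorname{Filt}Y$ for one such brick $Y$.

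By Lemma 3.1 and repeated use of the claim, one of these hearts contains a module of dimension $\beta$. By Lemma 2.3(c), that heart has the form $\operatorname{Filt}Y$. Since $\beta$ is primitive, $\beta=\dim Y$. Finally, $Y$ lies in $H(\mathcal F,\mathcal F')$ or in $H(\mathcal F',\mathcal G)$. ∎

**Proposition 3.3.** *If $X,Y$ are real bricks with $\operatorname{Hom}(X,Y)=0=\operatorname{Hom}(Y,X)$, then $\dim X$ and $\dim Y$ are the fundamental roots of the plane $P$ that they span.*

*Proof.* Put $\alpha=\dim X$ and $\beta=\dim Y$. By (1), $(\alpha,\beta)\le0$, so they do span a plane.

Suppose first that one brick is simple, say $X=S_i$. A simple root is fundamental in every plane containing it, so we need only consider $\beta$. Choose $\lambda$ vanishing on $P$ and on no integer vector $0\le\gamma\le\beta$ outside $P$. Let $S$ and $V$ be the generic fibres of $\lambda$-models of $S_i$ and $Y$. By (4) and (1), $V$ is a rigid brick with $\operatorname{Hom}(S,V)=0=\operatorname{Hom}(V,S)$.

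The composition factors of $V$ have dimension vectors in $P$. By Lemma 2.1(b) and (c), at most one isomorphism class other than $S$ occurs among them. So a simple submodule of $V$ is isomorphic to a simple quotient of $V$. Since $V$ is a brick, it is simple.

If $\beta$ were not fundamental, then $\beta=a\alpha_i+b\gamma$, with $\gamma$ the other fundamental root and $a,b\ge1$. From $(\beta,\beta)=2$ and $(\beta,\alpha_i)\le0$ we get $(\beta,\gamma)>0$. By Lemmas 2.2 and 3.1 there is a $\Pi^{\varepsilon\lambda}$-module $V'$ of dimension $\gamma$. By (1) there is a nonzero map between $V$ and $V'$ in some direction. Since $V$ is simple, $\beta\le\gamma$, a contradiction.

In general we use induction on the length of $X$, and assume that neither brick is simple. Choose $i$ such that $s_i\alpha$ has smaller height than $\alpha$. Since $\operatorname{End}(X\oplus Y)=k\times k$, no endomorphism of $X\oplus Y$ has image $S_i$. So $X\oplus Y$ lies in ${}^\perp S_i$ or in $S_i^\perp$, and we can reflect it. By induction, $s_i\alpha$ and $s_i\beta$ are the fundamental roots of $s_iP$. Neither equals $\alpha_i$, so $\alpha_i\notin s_iP$. Hence $s_i$ maps the positive roots of $s_iP$ bijectively onto those of $P$, and $\alpha,\beta$ are fundamental. ∎

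## 4. Proof of Theorem 2

### 4.1. Finite truncations

Fix $h\ge1$. Let $\Phi_h$ be the set of positive roots of height at most $h$, and put $N_h(\mathcal C)=N(\mathcal C)\cap\Phi_h$. Call a real brick *small* if its length is at most $h$.

For $\mathcal F\in\operatorname{torf}\mathcal A$, put $\mathcal F^+=\mathcal X^\perp$, where $\mathcal X$ is the set of small bricks in ${}^\perp\mathcal F$. This operation is monotone, and $\mathcal F\subseteq\mathcal F^+$. The classes ${}^\perp\mathcal F$ and ${}^\perp(\mathcal F^+)$ contain the same small bricks. So $\mathcal F^{++}=\mathcal F^+$, and $N_h(\mathcal F^+)=N_h(\mathcal F)$ by Proposition 3.2. The classes $\mathcal F^+$ form a finite poset $\mathcal L_h$ with minimum $0^+$ and maximum $\mathcal A$.

A *step* in $\mathcal L_h$ is a pair $\mathcal F\to\mathcal F_1^+$, where $\mathcal F_1$ covers $\mathcal F$ in $\operatorname{torf}\mathcal A$ and $H(\mathcal F,\mathcal F_1)=\operatorname{Filt}X$ with $X$ small. A step adds the single root $\dim X$ to $N_h$. A *path* is a sequence of steps, and its *word* is the sequence of roots added.

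**Lemma 4.1.** *If $\mathcal F\subseteq\mathcal G$ in $\mathcal L_h$, there is a path from $\mathcal F$ to $\mathcal G$. In particular, if $N_h(\mathcal G)\setminus N_h(\mathcal F)$ is empty then $\mathcal F=\mathcal G$, and if it has one element then $\mathcal F\to\mathcal G$ is a step.*

*Proof.* Assume $\mathcal F\ne\mathcal G$. The torsion class $\mathcal T={}^\perp\mathcal F$ is generated by finitely many small bricks. By Zorn's lemma it has a maximal proper torsion subclass $\mathcal T_1$ containing ${}^\perp\mathcal G$. Then $\mathcal F_1=\mathcal T_1^\perp\subseteq\mathcal G$ covers $\mathcal F$, with heart $\operatorname{Filt}X$ for a brick $X$.

Some small brick $Y\in\mathcal T$ is not in $\mathcal T_1$. Its quotient by its $\mathcal T_1$-torsion part is a nonzero object of $\operatorname{Filt}X$, and is rigid by Lemma 2.1(a). So $X$ is small, and $\mathcal F\to\mathcal F_1^+$ is a step with $\mathcal F_1^+\subseteq\mathcal G$. Now iterate. ∎

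**Lemma 4.2.** *Suppose $\mathcal W=H(\mathcal F,\mathcal G)$ is an exact abelian subcategory. Let $\theta$ be a linear form such that the slope $\mu=\theta/\operatorname{ht}$ is injective on $N_h(\mathcal W)$. Then some path from $\mathcal F^+$ to $\mathcal G^+$ lists $N_h(\mathcal W)$ in order of increasing slope.*

*Proof.* For $a\in\mathbb R$, let $\mathcal W_{>a}$ consist of the objects whose nonzero quotients in $\mathcal W$ all have slope $>a$. Let $\mathcal W_{\le a}$ consist of those whose nonzero subobjects in $\mathcal W$ all have slope $\le a$. By Harder–Narasimhan filtrations, these form a torsion pair in $\mathcal W$.

Put $\mathcal F_{(a)}=\mathcal G\cap\mathcal W_{>a}^\perp$. Then $\mathcal F\subseteq\mathcal F_{(a)}\subseteq\mathcal G$, with
$$H(\mathcal F,\mathcal F_{(a)})=\mathcal W_{\le a},\qquad H(\mathcal F_{(a)},\mathcal G)\subseteq\mathcal W_{>a}.$$
By Proposition 3.2, $N(\mathcal F_{(a)})=N(\mathcal F)\cup\{\beta\in N(\mathcal W):\mu(\beta)\le a\}$. By Lemma 4.1, the classes $\mathcal F_{(a)}^+$ form the required path. ∎

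**Lemma 4.3.** *Let $\mathcal F\to\mathcal F_1^+$ and $\mathcal F\to\mathcal F_2^+$ be different steps, adding roots $\beta_1$ and $\beta_2$. Then $\beta_1,\beta_2$ are the fundamental roots of a plane $P$. The two steps extend to paths $p_1,p_2$ with a common endpoint, whose words lie in $P$ and are reverses of each other.*

*Proof.* Let $X_1,X_2$ be the bricks of the two steps. Put $\mathcal T={}^\perp\mathcal F$ and $\mathcal T_j={}^\perp\mathcal F_j$. For $M\in\mathcal T$, the quotient of $M$ by its $\mathcal T_j$-torsion part lies in $\operatorname{Filt}X_j=\operatorname{add}X_j$. Hence $\mathcal T_j=\mathcal T\cap{}^\perp X_j$, and every nonzero map $M\to X_j$ is onto with kernel in $\mathcal T$.

Consider a nonzero map $X_1\to X_2$. Its kernel lies in $\mathcal T$ and is a proper submodule of $X_1$, so the kernel is zero. The map is then an isomorphism, contradicting $\mathcal T_1\ne\mathcal T_2$. By symmetry, $X_1$ and $X_2$ are Hom-orthogonal, and Proposition 3.3 gives the first assertion.

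Let $\mathcal G=\mathcal F_1\vee\mathcal F_2$ and $\mathcal W=H(\mathcal F,\mathcal G)$. A nonzero $M\in\mathcal W$ is not in ${}^\perp\mathcal G=\mathcal T_1\cap\mathcal T_2$, so it maps onto some $X_j$ with kernel in $\mathcal W$. Thus $\mathcal W=\operatorname{Filt}(X_1,X_2)$. By Ringel's simplification, this is an exact abelian subcategory with simple objects $X_1,X_2$.

Choose $\theta$ with $\mu(\beta_1)<\mu(\beta_2)$. Apply Lemma 4.2 to $\theta$ and to $-\theta$ to get paths $p_1,p_2$ with reversed words in $P$. For $a=\mu(\beta_1)$, the class $\mathcal F_{(a)}$ contains $\mathcal F$ and $X_1$, hence $\mathcal F_1$, and it has the same $N_h$ as $\mathcal F_1$. So $p_1$ begins with $\mathcal F\to\mathcal F_1^+$, by Lemma 4.1. The same argument applies to $p_2$. ∎

The next two proofs are local-to-global arguments in the style of [BEZ].

**Proposition 4.4.** *For every $\mathcal F\in\operatorname{torf}\mathcal A$, the set $N(\mathcal F)$ is biclosed.*

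*Proof.* The word of a path from $0^+$ to $\mathcal A$ is an ordering of $\Phi_h$. Call the path *admissible* if this ordering restricts to an angular order in every plane. Lemma 4.2, with $\mathcal W=\mathcal A$ and $\theta$ generic, gives one admissible path.

We prove the following by downward induction on $\mathcal E\in\mathcal L_h$: if $q$ is a path from $0^+$ to $\mathcal E$ and $p,p'$ are paths from $\mathcal E$ to $\mathcal A$, then $qp$ is admissible if and only if $qp'$ is.

If $p$ and $p'$ have the same first step, this is the induction hypothesis. Otherwise, extend their first steps to $p_1,p_2$ by Lemma 4.3, and continue to $\mathcal A$ by a common path $r$. By induction it suffices to compare $qp_1r$ and $qp_2r$. Their words differ by reversing a consecutive block in a plane $P$, and the ends of this block are the fundamental roots of $P$.

If either word is admissible, the block must therefore be all of $P\cap\Phi_h$. Reversing it gives the other angular order on $P$. Any other plane contains at most one root of the block, so its order is unchanged. This completes the induction.

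Hence all paths from $0^+$ to $\mathcal A$ are admissible. One of them passes through $\mathcal F^+$, so $N_h(\mathcal F)$ is an initial segment of an admissible word. Since $h$ is arbitrary, $N(\mathcal F)$ is biclosed. ∎

**Proposition 4.5.** *If $C\subseteq\Phi^+$ is closed and $N(\mathcal F_j)\subseteq C$ for all $j$, then $N(\bigvee_j\mathcal F_j)\subseteq C$.*

*Proof.* Call $\mathcal E\in\mathcal L_h$ *good* if $N_h(\mathcal E)\subseteq C$. By Lemma 4.1, every good element is reached from $0^+$ through good elements. If two different steps from one element have good targets, the paths of Lemma 4.3 consist of good elements, because $C$ is closed.

So the step relation on good elements is terminating and locally confluent. By Newman's diamond lemma it has a unique terminal element $\mathcal G$, which contains every good element. Thus $\mathcal F_j\subseteq\mathcal F_j^+\subseteq\mathcal G$ for all $j$, and $N_h(\bigvee\mathcal F_j)\subseteq C$. This holds for every $h$. ∎

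### 4.2. Surjectivity

For $B\subseteq\Phi^+$ put
$$s_i\cdot B=s_i(B\setminus\{\alpha_i\})\cup(\{\alpha_i\}\setminus B),$$
as in [Dy2]. This is an involution that commutes with complements. It preserves biclosedness. Indeed, $s_i$ permutes the planes not containing $\alpha_i$ and respects their positive roots, while in a plane containing $\alpha_i$ it reverses the angular order of the other positive roots.

Transposing matrices and exchanging $a$ with $a^*$ gives a duality $D$ of $\mathcal A$ that preserves dimension vectors. By Proposition 3.2,
$$N(D({}^\perp\mathcal F))=\Phi^+\setminus N(\mathcal F).\tag{6}$$
The map $\mathcal F\mapsto D({}^\perp\mathcal F)$ is an order-reversing bijection of $\operatorname{torf}\mathcal A$.

**Lemma 4.6.** *If $S_i\in\mathcal F$, then $\mathcal F'=\Sigma_i(\mathcal F\cap{}^\perp S_i)$ is a torsion-free class and $N(\mathcal F')=s_i\cdot N(\mathcal F)$. The set $N(\operatorname{torf}\mathcal A)$ is stable under $B\mapsto s_i\cdot B$.*

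*Proof.* Closure under extensions follows from §2.2. A submodule of $\Sigma_iM\in\mathcal F'$ lies in $S_i^\perp$, so its inclusion is $\Sigma_if$ for some $f:M'\to M$ in ${}^\perp S_i$. The kernel of $f$ is supported at $i$, so it lies in $\operatorname{add}S_i\subseteq\mathcal F$. Hence $M'\in\mathcal F$, and $\mathcal F'$ is closed under submodules.

Since $\mathcal F\cap{}^\perp S_i=H(\operatorname{add}S_i,\mathcal F)$, Proposition 3.2 gives the formula for $N(\mathcal F')$. This proves stability when $\alpha_i\in B$. The other case follows from (6). ∎

**Proposition 4.7.** *Every biclosed set $B$ equals $N(\mathcal F)$ for some $\mathcal F$.*

*Proof.* By Proposition 4.5 it suffices to find, for each $\beta\in B$, a class $\mathcal F$ with $\beta\in N(\mathcal F)\subseteq B$. We use induction on the height of $\beta$, for all $B$ at once. For $\beta=\alpha_i$, take $\operatorname{add}S_i$.

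Otherwise choose $i$ such that $s_i\beta$ has smaller height. By induction there is $\mathcal G$ with $s_i\beta\in N(\mathcal G)\subseteq s_i\cdot B$. If $\alpha_i\in s_i\cdot B$, replace $\mathcal G$ by $\mathcal G\vee\operatorname{add}S_i$; the inclusion persists by Proposition 4.5. Now $N(\mathcal G)$ and $s_i\cdot B$ either both contain $\alpha_i$ or both omit it. Hence $\beta\in s_i\cdot N(\mathcal G)\subseteq B$, and Lemma 4.6 finishes the proof. ∎

### 4.3. End of the proof

By Propositions 4.4 and 4.7, $N$ maps $\operatorname{torf}\mathcal A$ onto $\mathrm{Bic}$.

**(b)** The biclosed set $N(\bigvee\mathcal F_j)$ contains every $N(\mathcal F_j)$. By Proposition 4.5 it lies in every closed set containing their union. This proves the assertions about joins. Meets follow by (6).

**(a)** Suppose $N(\mathcal F)\subseteq N(\mathcal G)$. Then $N(\mathcal F\vee\mathcal G)=N(\mathcal G)$, so $H(\mathcal G,\mathcal F\vee\mathcal G)$ contains no real brick. If $X\in\mathcal F$ is a real brick, its ${}^\perp\mathcal G$-torsion part is a rigid object of this heart. That part is zero by Lemma 2.3(c), so $X\in\mathcal G$. The converse is clear.

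**(c)** Let $B'$ cover $B$ in $\mathrm{Bic}$. By (b) we can choose $\mathcal F\subseteq\mathcal G$ with $N(\mathcal F)=B$ and $N(\mathcal G)=B'$. Their heart contains a real brick $X$. By Lemma 2.3(b) and Proposition 3.2, we may choose them so that the heart is $\operatorname{Filt}X$. So $B'\setminus B=\{\dim X\}$.

A maximal chain is closed under unions and intersections. For each root $\beta$, the smallest member $B_\beta$ containing $\beta$ covers the largest member omitting it. These two members therefore differ only by $\beta$. Order the roots by inclusion of the sets $B_\beta$. This is a total order whose initial sections are the members of the chain, and these sections determine the order.

**(d)** By (a) and (6), the real bricks of $\mathcal G$ and of ${}^\perp\mathcal F$ depend only on $N(\mathcal G)$ and $N(\mathcal F)$. So we may use the classes chosen in (c), whose heart has $X$ as its only brick.

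For a reduced word $\mathbf w=s_i\mathbf w'$, the first brick is $S_i=L^1_{\mathbf w}$. By Lemma 4.6, for $j\ge2$ the functor $\Sigma_i$ takes the $j$-th brick of $\mathbf w$ to the $(j-1)$-st brick of $\mathbf w'$. By induction, the $j$-th brick is $L^{j-1}_{\mathbf w'}\otimes_\Lambda I_i$. This equals $L^j_{\mathbf w}$ by [AIRT, Proposition 2.2]. ∎

## 5. Proof of Theorem 1

In this section, Ext groups are taken over $kQ$.

### 5.1. Exceptional modules and $c$-planes

We use two known results.

* Up to reversing the order, the factorizations of $c$ into $n$ reflections are given by the dimension vectors of the complete exceptional sequences [IS].
* An exceptional sequence of length $r$ extends to a complete one. The exact abelian extension-closed subcategory that it generates is equivalent to the representations of an acyclic quiver with $r$ vertices [CB2].

Thus $\Phi_c$ is the set of dimension vectors of exceptional modules, and such a module is determined by its dimension vector. The $c$-planes are the planes spanned by exceptional pairs.

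Let $A,A'$ be the simple objects of the subcategory generated by an exceptional pair, labelled so that $\operatorname{Ext}^1(A,A')=0$. By Proposition 3.3 their dimension vectors are the fundamental roots of the plane, and $\dim A$ is the first root. The labelling is ambiguous only when the plane has no other positive roots. Every positive real root of a two-vertex acyclic quiver belongs to an exceptional module. Therefore:

> **(∗)** Every positive root $\gamma$ of a $c$-plane lies in $\Phi_c$. If $\gamma$ is not fundamental and $\alpha$ is the first root, then $E_\alpha$ is a proper submodule of $E_\gamma$.

Since $kQ$ is hereditary, $\operatorname{Ext}^1(Y,Z)=0$ whenever $Y$ is a submodule and $Z$ a quotient of the same rigid module. In particular, if $E$ is exceptional, $Y$ is a nonzero submodule and $Z$ is a nonzero quotient, then
$$\langle Y,E\rangle>0,\qquad\langle E,Z\rangle>0.\tag{7}$$

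The next lemma shows that the submodules in (∗) detect torsion.

**Lemma 5.1.** *Let $(\mathcal T,\mathcal F)$ be a torsion pair in $\operatorname{mod}kQ$, and let $E$ be an exceptional module lying in neither class. Then $\dim E$ is a non-fundamental root of a $c$-plane whose first root $\alpha$ satisfies $E_\alpha\notin\mathcal F$.*

*Proof.* Let $Y$ be the torsion part of $E$, so that $0\ne Y\ne E$. It is rigid by Lemma 2.1(a), and $\operatorname{Hom}(Y,Y)=\operatorname{Hom}(Y,E)$. Hence $\langle Y,Y\rangle=\langle Y,E\rangle=:d>0$. Put
$$\theta(v)=\langle Y,v\rangle-d\,\frac{\operatorname{ht}v}{\operatorname{ht}\dim E}.$$
Then $\theta(E)=0$ and $\theta(Y)>0$.

Schofield's weight $\theta_0=\langle E,-\rangle-\langle-,E\rangle$ from [Sc] also vanishes on $E$. It is negative on every nonzero proper submodule $U$, by (7) and because $\operatorname{Hom}(E,U)=0$. These strict inequalities survive a small perturbation of $\theta_0$ inside the space $\Theta$ of linear forms vanishing on $E$.

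Pairs of integer vectors between $0$ and $\dim E$ cut out finitely many subspaces $Z\subseteq\Theta$ of codimension two. Perturb $\theta_0$ so that it lies in no $Z+\mathbb R\theta$. Then the segment $[\theta_0,\theta)$ meets no such $Z$.

Let $\theta_1$ be the first point of the segment from $\theta_0$ to $\theta$ that vanishes on a nonzero proper submodule of $E$. It is an interior point, since $\theta(Y)>0$. Then $E$ is a non-simple object of the exact abelian category $\mathcal W$ of $\theta_1$-semistable modules. By the choice of $\theta_0$, its composition factors in $\mathcal W$ have dimension vectors in a two-dimensional subspace. By Lemma 2.1 they are exceptional and fall into at most two isomorphism classes.

Let $A$ be a simple subobject and $A'$ a simple quotient of $E$ in $\mathcal W$. They are not isomorphic, since $E$ is a non-simple brick. So they are Hom-orthogonal, and $\dim E$ is a positive combination of their dimension vectors. Also $\operatorname{Ext}^1(A,A')=0$. Thus they span a $c$-plane with first root $\dim A$, in which $\dim E$ is not fundamental.

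Finally, $\theta_0(A)<0=\theta_1(A)$ gives $\theta(A)>0$. Hence $\langle Y,A\rangle>0$, so $\operatorname{Hom}(Y,A)\ne0$ and $A\notin\mathcal F$. ∎

**Corollary 5.2.** *If $\mathcal G\in\operatorname{torf}\mathcal A$ and $N(\mathcal G)$ is $c$-aligned, then $E_\beta\in\mathcal G$ for all $\beta\in N(\mathcal G)\cap\Phi_c$.*

*Proof.* The torsion pair $({}^\perp\mathcal G,\mathcal G)$ restricts to a torsion pair in $\operatorname{mod}kQ$. Take a counterexample $\beta$ of minimal height. By Proposition 3.2, $E_\beta\notin{}^\perp\mathcal G$. Lemma 5.1 gives a first root $\alpha$ of smaller height with $E_\alpha\notin\mathcal G$. By alignment $\alpha\in N(\mathcal G)$, which contradicts minimality. ∎

### 5.2. Part (a)

The set $\operatorname{Inv}(\mathcal F)$ is biclosed by Theorem 2. It contains $\beta$ whenever $E_\beta\in\mathcal F$.

Suppose $E_\beta\notin\mathcal F$, and let $Y\ne0$ be its torsion part. Then $\langle Y,\beta\rangle>0$ by (7), whereas $\langle Y,M\rangle\le0$ for all $M\in\mathcal F$. Every element of $\operatorname{Inv}(\mathcal F)$ is a sum of dimension vectors of objects of $\mathcal F$, so $\beta\notin\operatorname{Inv}(\mathcal F)$. This determines $\operatorname{Inv}(\mathcal F)\cap\Phi_c$, and alignment follows from (∗).

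Now let $\operatorname{char}k=0$ and $\beta\in\Phi^+$. By Kac's theorem there is a unique indecomposable $kQ$-module $M_\beta$ of dimension $\beta$. Let $x$ be its tuple of matrices, and choose $\lambda$ as in (5).

A representation of $Q$ extends to a $\Pi^\lambda$-module if $\lambda$ vanishes on the dimension vectors of all its direct summands [CB4, Theorem 3.3]. So $x$ extends to some $(x,y)$, and $(x,\varepsilon y)$ is a $\lambda$-model with reduction $M_\beta$. Its generic fibre $V$ restricts on $Q$ to $M_\beta\otimes_k\overline K$. As in the proof of Proposition 3.2, $V$ is also the generic fibre of a model of any real brick $X$ of dimension $\beta$. So (4) gives
$$\operatorname{Hom}_\Lambda(X,M_\beta)\ne0,\qquad\hom_{kQ}(Y,M_\beta)\le\hom_{kQ}(Y,X|_Q)\quad\text{for all }Y\in\operatorname{mod}kQ.$$

If $M_\beta\in\mathcal F$, the first relation shows that $\beta\notin N({}^\perp\widetilde{\mathcal F})$, so $\beta\in\operatorname{Inv}(\mathcal F)$. Conversely, if some such $X$ lies in $\widetilde{\mathcal F}$, then $X|_Q\in\mathcal F$. The second relation, applied to torsion modules $Y$, then gives $M_\beta\in\mathcal F$.

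### 5.3. Part (b)

Let $\mathcal F$ be generated by exceptional modules, and put $B=\operatorname{Inv}(\mathcal F)$. Suppose $B'=N(\mathcal G)$ is a biclosed subset of $B$ containing $B\cap\Phi_c$. By (∗), alignment depends only on the roots in $\Phi_c$, so $B'$ is aligned. By Corollary 5.2, $\mathcal G$ contains every exceptional module of $\mathcal F$. Hence $\widetilde{\mathcal F}\subseteq\mathcal G$ and $B\subseteq B'$. So $B$ is $c$-sortable.

Conversely, let $B=N(\mathcal G)$ be $c$-sortable. Let $\mathcal F\subseteq\operatorname{mod}kQ$ be generated by the exceptional modules in $\mathcal G$. Then $\operatorname{Inv}(\mathcal F)\subseteq B$, and $\operatorname{Inv}(\mathcal F)$ contains $B\cap\Phi_c$ by Corollary 5.2. Hence $\operatorname{Inv}(\mathcal F)=B$.

Finally, $\operatorname{Inv}$ preserves inclusions. By (a), it also reflects them on classes generated by exceptional modules.

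### 5.4. Part (c)

Let $B=\operatorname{Inv}(\mathcal F)$ as in (b). We claim that the summands of $T_B$ are exactly the indecomposables $E\in\mathcal F$ with $\operatorname{Ext}^1(\mathcal F,E)=0$.

Such an $E$ is exceptional and has $\langle M,E\rangle\ge0$ for all $M\in\mathcal F$. So $\dim E\in\operatorname{fin}B$.

Now let $E\in\mathcal F$ be exceptional with $\operatorname{Ext}^1(\mathcal F,E)\ne0$. By the Auslander–Reiten formula, the exceptional module $\tau^{-1}E$ has a nonzero map to $\mathcal F$. Its torsion-free quotient is therefore nonzero, and it is rigid by Lemma 2.1(a). Let $E'$ be an indecomposable summand of this quotient. Then $\dim E'\in B$, and by (7),
$$\langle E',E\rangle=-\langle\tau^{-1}E,E'\rangle<0.$$
So $\dim E\notin\operatorname{fin}B$, which proves the claim.

In particular $T_B$ is rigid. The class $\mathcal F$ and the set $B$ have the same support. If $|\operatorname{fin}B|=|\operatorname{supp}B|$, then $T_B$ is tilting on this support.

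For any support tilting module $T$, classical tilting theory says that $\operatorname{Sub}T$ consists of the modules $M$ on its support with $\operatorname{Ext}^1(M,T)=0$. It is a torsion-free class whose Ext-injectives are $\operatorname{add}T$. Hence $\mathcal F\subseteq\operatorname{Sub}T_B\subseteq\mathcal F$.

Conversely, let $T$ be basic support tilting. Then $\operatorname{Sub}T$ is generated by exceptional modules, so $B=\operatorname{Inv}(\operatorname{Sub}T)$ is $c$-sortable. The claim gives $T_B\cong T$, and so $|\operatorname{fin}B|=|\operatorname{supp}B|$.

### 5.5. Part (d)

Let $w$ be $c$-sortable. By [AIRT], the indecomposables of $\operatorname{Sub}T_w$ are exceptional and their dimension vectors form $\operatorname{Inv}(w)$. So the biclosed set $\operatorname{Inv}(w)$ equals $\operatorname{Inv}(\operatorname{Sub}T_w)\cap\Phi_c$. By (b) and the minimality in the definition of sortability, $\operatorname{Inv}(w)=\operatorname{Inv}(\operatorname{Sub}T_w)$. Then (c) gives $T_{\operatorname{Inv}(w)}\cong T_w$.

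For the converse, we first show that if $N(\mathcal G)$ is finite, then every brick in $\mathcal G$ is real. Take a counterexample $X\in\mathcal G$ with $|N(\mathcal G)|$ minimal, and a simple submodule $S_i\subset X$. Then $S_i\in\mathcal G$ and $X\in{}^\perp S_i$. By Lemma 4.6, $\Sigma_iX$ gives a smaller counterexample, a contradiction.

So if $\operatorname{Inv}(\mathcal F)$ is finite, every brick in $\mathcal F$ is exceptional. By a lemma of Ringel, an indecomposable $kQ$-module that is not a brick has a submodule that is a non-rigid brick [CB1, §2]. Hence every indecomposable in $\mathcal F$ is exceptional, and $\mathcal F$ is finite. By [AIRT], $\mathcal F=\operatorname{Sub}T_w$ for a $c$-sortable $w$.

### 5.6. Part (e)

Write $\operatorname{exc}\mathcal C$ for the set of exceptional modules in $\mathcal C$. By (b), $\mathrm{Sort}_c$ is isomorphic to the poset of sets $\operatorname{exc}\mathcal F$, where $(\mathcal T,\mathcal F)$ runs over the torsion pairs of $\operatorname{mod}kQ$. This family is closed under intersections, so it is a complete lattice.

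By Lemma 2.1(a), the torsion part and the torsion-free quotient of an exceptional module are sums of exceptional modules. Hence $\operatorname{exc}\mathcal F$ and $\operatorname{exc}\mathcal T$ are each other's Hom-perpendiculars among exceptional modules. So meets are computed by intersecting the sets $\operatorname{exc}\mathcal F$, and joins by intersecting the sets $\operatorname{exc}\mathcal T$.

For $B=N(\mathcal G)$, let $\pi(B)\subseteq B$ be the sortable set corresponding to $\operatorname{exc}\mathcal G$. It is well defined by Theorem 2(a). The same theorem shows that $\operatorname{Inv}(\mathcal F)\subseteq B$ implies $\operatorname{exc}\mathcal F\subseteq\operatorname{exc}\mathcal G$. So $\pi(B)$ is the largest sortable subset of $B$.

In $\operatorname{torf}\mathcal A$, meets are intersections of torsion-free classes, and joins correspond to intersections of torsion classes. Together with Theorem 2(b), this shows that $\pi$ preserves arbitrary meets and joins.

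For the last assertion we use the dual of [DIJ, Theorem 3.1]. If $T$ is support tilting and $\mathcal F\ne\operatorname{Sub}T$ is a torsion-free class comparable with $\operatorname{Sub}T$, then $\operatorname{Sub}T'$ lies between them for some mutation $T'$ of $T$. Mutations are exactly the cover relations among the classes $\operatorname{Sub}T$ [AIR]. So the neighbours of $\operatorname{Inv}(\operatorname{Sub}T)$ in the Hasse diagram of $\mathrm{Sort}_c$ are exactly those given by the mutations of $T$. The exchange graph contains $T=0$, and it is connected by [BMRRT, Proposition 3.5]. It is therefore the component of $\varnothing$. ∎

## References

* [AIR] T. Adachi, O. Iyama, I. Reiten, *τ-tilting theory*, Compos. Math. 150 (2014).
* [AIRT] C. Amiot, O. Iyama, I. Reiten, G. Todorov, *Preprojective algebras and c-sortable words*, arXiv:1002.4131.
* [AY] J. Abou-Yassin, *A generalization in affine type A of Coxeter sortable elements and Reading's bijection with noncrossing partitions*, arXiv:2605.02668.
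* [Ba] G. Barkley, *Extended weak order for $\widetilde S_n$ and the lattice of torsion classes*, Sém. Lothar. Combin. 93B (2025), Art. 108.
* [BD] G. Barkley, C. Defant, *The affine Tamari lattice*, arXiv:2502.07198.
* [B+] G. Barkley, C. Defant, P. Hersh, J. McCammond, T. McConville, D. Speyer, *Extended weak order in all rank three Coxeter groups*, arXiv:2610.38849.
* [BS] G. Barkley, D. Speyer, *Affine extended weak order is a lattice*, arXiv:2311.05737.
* [BK] P. Baumann, J. Kamnitzer, *Preprojective algebras and MV polytopes*, Represent. Theory 16 (2012).
* [BKT] P. Baumann, J. Kamnitzer, P. Tingley, *Affine Mirković–Vilonen polytopes*, Publ. Math. IHÉS 120 (2014).
* [BEZ] A. Björner, P. Edelman, G. Ziegler, *Hyperplane arrangements with a lattice of regions*, Discrete Comput. Geom. 5 (1990).
* [BMRRT] A. Buan, R. Marsh, M. Reineke, I. Reiten, G. Todorov, *Tilting theory and cluster combinatorics*, Adv. Math. 204 (2006).
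* [CB1] W. Crawley-Boevey, *Lectures on representations of quivers*, Oxford, 1992.
* [CB2] W. Crawley-Boevey, *Exceptional sequences of representations of quivers*, CMS Conf. Proc. 14 (1993).
* [CB3] W. Crawley-Boevey, *On the exceptional fibres of Kleinian singularities*, Amer. J. Math. 122 (2000).
* [CB4] W. Crawley-Boevey, *Geometry of the moment map for representations of quivers*, Compos. Math. 126 (2001).
* [CBH] W. Crawley-Boevey, M. Holland, *Noncommutative deformations of Kleinian singularities*, Duke Math. J. 92 (1998).
* [DST] W. Dana, D. Speyer, H. Thomas, *Shard modules*, arXiv:2303.16332.
* [DIJ] L. Demonet, O. Iyama, G. Jasso, *τ-tilting finite algebras, bricks and g-vectors*, arXiv:1503.00285.
* [DIRRT] L. Demonet, O. Iyama, N. Reading, I. Reiten, H. Thomas, *Lattice theory of torsion classes: Beyond τ-tilting theory*, arXiv:1711.01785.
* [Dy1] M. Dyer, *Reflection subgroups of Coxeter systems*, J. Algebra 135 (1990).
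* [Dy2] M. Dyer, *On the weak order of Coxeter groups*, Canad. J. Math. 71 (2019).
* [GPX] Y. Gao, Y. Peng, H. Xu, *Bounded joins of biclosed sets*, arXiv:2609.27253.
* [IS] K. Igusa, R. Schiffler, *Exceptional sequences and clusters*, J. Algebra 323 (2010).
* [IT] C. Ingalls, H. Thomas, *Noncrossing partitions and representations of quivers*, Compos. Math. 145 (2009).
* [La] S. Langton, *Valuative criteria for families of vector bundles on algebraic varieties*, Ann. of Math. 101 (1975).
* [Mi] Y. Mizuno, *Classifying τ-tilting modules over preprojective algebras of Dynkin type*, arXiv:1304.0667.
* [MT] Y. Mizuno, H. Thomas, *Torsion pairs for quivers and the Weyl groups*, arXiv:1804.02148.
* [Mu] S. Mukai, *On the moduli space of bundles on K3 surfaces I*, in *Vector bundles on algebraic varieties*, Tata Institute, 1987.
* [RS1] N. Reading, D. Speyer, *Sortable elements in infinite Coxeter groups*, Trans. Amer. Math. Soc. 363 (2011).
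* [RS2] N. Reading, D. Speyer, *Cambrian frameworks for cluster algebras of affine type*, Trans. Amer. Math. Soc. 370 (2018).
* [Ri] C. M. Ringel, *The regular components of the Auslander–Reiten quiver of a tilted algebra*, Chinese Ann. Math. Ser. B 9 (1988).
* [Sc] A. Schofield, *General representations of quivers*, Proc. London Math. Soc. 65 (1992).
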